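\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fX}{\mathfrak{X}}
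\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\ab}{|\cdot|}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Super-positivity in large degree]{Super-positivity of almost all L-functions \\ in a family of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ve>0$ and fix a sufficiently large integer $n$. We consider a family of self dual cusp forms on $\GL(2n)$ of conductor $q^{2n+1}$. For infinitely many primes $q$, we prove that a proportion at least $1-\ve$ of their L-functions are super-positive and are positive on $[1/2,\infty)$. The forms are counted without weights, and no hypothesis on zeros is assumed. We also show that almost all of these L-functions have their low-lying zeros on the critical line. With harmonic weights, the zeros obey the Katz--Sarnak law as $n\to\infty$, with no restriction on Fourier support.
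\end{abstract}

\maketitle

\section{Introduction}

Following Yun and Zhang \cite{YZ}, we call a self dual L-function \emph{super-positive} if its completion $\Lambda(s)$ has three properties. Its derivatives at $s=1/2$ are non-negative. Its derivatives at real $s>1/2$ are positive. Finally, $\Lambda^{(k)}(1/2)>0$ implies $\Lambda^{(k+2)}(1/2)>0$. All three follow from the Riemann hypothesis. By an argument of Stark and Zagier \cite{SZ}, it is enough to exclude zeros $\beta+i\gamma$ with $\beta>1/2$ and $|\gamma|\le\beta-1/2$.

Goldfeld and Huang \cite{GH1,GH2} proved super-positivity for positive proportions of classical modular forms. In weight $2$ and large prime level they obtained $12\%$, and they excluded real zeros to the right of $1/2$ for $49\%$. Conrey and Soundararajan \cite{CS} had earlier excluded real zeros for $20\%$ of a family of quadratic Dirichlet L-functions. These proportions stop short of $100\%$ because the length of the mollifier is a bounded power of the conductor. In this paper we make that power as large as we wish, by taking the degree large but fixed.

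Fix integers $k_1>\dots>k_n>0$, called the \emph{weight}. Let $\Pi_\infty$ be the representation of $\GL_{2n}(\mathbb R)$ with parameter $\bigoplus D_{k_i}$, where $D_k$ is induced from $z\mapsto(z/\bar z)^k$. We always assume that $k_n$ and the gaps $k_i-k_{i+1}$ exceed a constant depending only on $n$. For a prime $q\equiv(-1)^n \pmod 4$, let $\Pi_q$ be one of the self dual supercuspidal representations of $\GL_{2n}(\Q_q)$ of conductor
\[
 Q=q^{2n+1}
\]
described in \S\ref{ss:family}. Let $H_n(q)$ be the set of self dual cuspidal automorphic representations of $\GL_{2n}$ over $\Q$ that have these two components and are unramified elsewhere. It is finite, and it is non-empty for large $q$. Its members are of orthogonal type, like quadratic characters, and for this type even $L(1/2,\Pi)\ge0$ is not known in general.

In \S\ref{ss:primes} we define a set $\cP_n$ of upper density one among the primes $q\equiv(-1)^n\pmod 4$. Our main result is the following.

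\begin{theorem}\label{thm:SP}
Let $\ve>0$ and $n\ge n_0(\ve)$, and fix a weight. For all sufficiently large $q\in\cP_n$, there are at least $(1-\ve)|H_n(q)|$ forms $\Pi\in H_n(q)$ such that $L(s,\Pi)$ is super-positive and $L(\sigma,\Pi)>0$ for every $\sigma\ge1/2$.
\end{theorem}

This follows from a local form of the Riemann hypothesis.

\begin{theorem}\label{thm:RH}
Let $\ve,T>0$ and $n\ge n_0(\ve,T)$, and fix a weight. For all sufficiently large $q\in\cP_n$, at least $(1-\ve)|H_n(q)|$ forms $\Pi\in H_n(q)$ have the following property. Every nontrivial zero $\beta+i\gamma$ of $L(s,\Pi)$ with
\[
 |\gamma|\le|\beta-1/2|+T/\log Q
\]
is simple and satisfies $\beta=1/2$ and $\gamma\ne0$.
\end{theorem}

With the harmonic weights $\omega_\Pi$ of \S\ref{ss:family}, we also obtain the distribution of these zeros predicted by Katz and Sarnak \cite{KS}.

\begin{theorem}\label{thm:KS}
Let $n\to\infty$. For each $n$ choose a weight, and a prime $q\in\cP_n$ that is sufficiently large in terms of $n$ and the weight. Choose $\Pi\in H_n(q)$ with probability proportional to $\omega_\Pi$. Then the points $(\rho-\frac12)\log Q/(2\pi i)$, for $\rho$ a nontrivial zero of $L(s,\Pi)$, converge in law as a point process in $\mathbb C$. The limit is the scaling limit at $0$ of the eigenangles of a Haar distributed matrix in $\mathrm{USp}(2N)$.
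\end{theorem}

Earlier results on low-lying zeros restrict the Fourier support of the test function, even under the Riemann hypothesis. For the one-level density of modular forms, the support is $(-2,2)$ in \cite{ILS}. After averaging over the level, it is $(-4,4)$ in \cite{BCL}, and $(-3,3)$ for each root number in \cite{CLM}. For general groups, Shin and Templier \cite{ST} treat small support.

We now describe the proof. In \S\ref{sec:PTF} we expand the Petersson formula for $\mathrm{SO}(2n)$ into terms $T_j$, where $T_j$ is an integral over the automorphic spectrum of $\GL(j)$. A Dirichlet polynomial of length $Q^A$ sees only the ranks $j=O(A)$, and only representations of conductor $Q^{O_A(1/n)}$. For large $n$ the M\"obius function cancels against all of these, by a log-free zero density estimate (\S\ref{sec:zeros}). The Eisenstein series put Rankin--Selberg L-functions in the denominator, and no standard zero-free region is known for these. We handle them in \S\ref{sec:near} with a contour adapted to their zeros. The result is the ratios conjecture with mollifiers of length $Q^A$. We pass to the whole triangle in \S\ref{sec:away}, and we remove the weights, uniformly in $n$, in \S\ref{sec:weights}.

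Several ideas come from earlier work. The term $T_1$ corresponds to the expansion of Kloosterman sums in Dirichlet characters in \cite{ILS}. The full expansion is an analogue of the Borodin--Okounkov formula \cite{BO} and of the ``swaps'' of Conrey and Keating \cite{CK}. The vanishing of most Bruhat cells in large rank was exploited by Blomer \cite{Bl}. The link between long mollifiers and ratios is due to Farmer \cite{Fa}. The power sum arguments of \S\ref{sec:zeros} follow Gallagher \cite{Ga}, Soundararajan--Thorner \cite{SoT} and Thorner \cite{Th}.

\begin{remark}
The degree depends on $\ve$, and we do not improve the proportion in weight $2$. The primes outside $\cP_n$ come from possible Landau--Siegel zeros of standard L-functions. If there are none, then $\cP_n$ may be taken to contain all large $q\equiv(-1)^n\pmod4$. We use Arthur's classification \cite{Ar13}, whose remaining inputs are supplied in \cite{AG,HD}. The recent formula of Lapid, Mao and Morimoto \cite{LMM} is used only to remove the weights.
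\end{remark}

\section{Preliminaries}

Put $\cL=\log q$. A subscript $n$ allows an implied constant to depend on $n$ and the weight. Other implied constants depend on neither. All estimates are asserted for $q$ large in terms of $n$, the weight and the other fixed parameters.

\subsection{The family and its harmonic weights}\label{ss:family}

Let $E=\Q(e')$, where $e'=\sqrt{(-1)^nq}$, and let $\chi$ be its quadratic character. Let $G$ be the special orthogonal group of the sum of $n-1$ hyperbolic planes $\Q e_i\oplus\Q e_{-i}$ and of $E$ with its norm form. Put $e_n=1\in E$, and order the basis as $e_1,\dots,e_n,e',e_{1-n},\dots,e_{-1}$. Let $N$ be the upper triangular maximal unipotent subgroup. The standard character $\psi$ of $\A/\Q$ gives a character $\psi(u)=\psi(u_{12}+\dots+u_{n-1,n})$ of $N(\A)$. Let $K_p$ be the stabilizer of the standard lattice, which is hyperspecial for $p\ne q$. The reflection $c$ in $e'$ preserves all these data.

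Let $\pi_\infty$ be a $\psi$-generic discrete series representation with parameter $\bigoplus D_{k_i}$. Let $\pi_q$ be a simple supercuspidal representation with $\pi_q(-1)=\pi_\infty(-1)$. It is induced from an affine generic character of $\pm I^+$, where $I^+\subset K_q$ is the pro-unipotent radical of an Iwahori subgroup. We take this character to be $\psi(tut^{-1})$ on $N\cap I^+$, where $t=\operatorname{diag}(q^{1-n},\dots,q^{-1},1,1,q,\dots,q^{n-1})$. Then $\pi_q$ has a Whittaker function $W_q$ supported on $\pm NtI^+t^{-1}$, with $|W_q|\le W_q(1)=1$. By Oi \cite{Oi}, the packet of $\pi_q$ is $\{\pi_q,\pi_q^c\}$, and its lift to $\GL_{2n}$ is simple supercuspidal. This lift is $\Pi_q$. Its parameter is irreducible and has Swan conductor $1$.

A cuspidal representation $\pi$ of $G$ with components $\pi_\infty,\pi_q$, unramified elsewhere, lifts to a member of $H_n(q)$ \cite{Ar13}. Conversely, every $\Pi\in H_n(q)$ is the lift of a globally generic $\pi$ of this kind, possibly with $\pi_q^c$ in place of $\pi_q$ \cite{GRS}. Such a $\Pi$ has root number $1$ \cite[Theorem 1.5.3]{Ar13}, and it is tempered at $p\neq q$ \cite{Cl}. Its Satake class $g_p$ therefore lies in the compact group $\mathrm O(2n)$, with $\det g_p=\chi(p)$.

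Let $S=\{\infty,q\}$ and give each $K_p$, $p\ne q$, volume one. For a nonzero $\varphi\in\pi$ fixed by these groups, with Whittaker function $W_\varphi$, put
\[
 \omega(\pi)=\frac1{2\|\varphi\|^2}\int_{N(\Q_S)\backslash G(\Q_S)}|W_\varphi(g)|^2\,dg .
\]
This does not depend on $\varphi$. The \emph{harmonic weight} $\omega_\Pi$ is the sum of $\omega(\pi)$ over the $\pi$ lifting to $\Pi$ in an orthogonal decomposition of the cuspidal spectrum, averaged over the two choices $\pi_q,\pi_q^c$. We write $\E^hF=\sum_\Pi\omega_\Pi F(\Pi)$.

A \emph{Hecke polynomial} is a finite linear combination $F$ of finite products $\prod_{p\ne q}F_p(g_p)$, where $F_p$ is a symmetric polynomial in the eigenvalues. Its \emph{length} is the largest value of $\prod p^{\deg F_p}$ that occurs, and $\|F\|$ is its supremum. Let $\E_p$ be the Haar average over $\{g\in\mathrm O(2n):\det g=\chi(p)\}$, and put $\E=\prod_p\E_p$.

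\subsection{Auxiliary L-functions}\label{ss:aux}

The letter $\nu$ denotes a unitary cuspidal representation of $\GL_d(\A)$, and we call $d$ its rank. Its \emph{twists} are the representations $\nu\ab^{it}$. Let $C(\nu)$ be its analytic conductor and put
\[
 \ell(\nu)=\log C(\nu)+d\cL .
\]
Let $a_p(\nu)$ be the multiset of inverse roots of its Euler factor at $p$. By \cite{LRS,MS}, these are at most $p^{1/2-\theta_d}$ in absolute value, where $\theta_d=1/(d^2+1)$. The corresponding bound holds at infinity.

\emph{From now on $\zeta$ and the L-functions of such representations denote the Euler products over $p\ne q$ formed from the multisets $a_p$.} Thus
\[
 \log L(s,\nu\times\tilde\nu')=\sum_mb_\nu(m)\overline{b_{\nu'}(m)}\,m^{-s},\qquad b_\nu(p^k)=k^{-1/2}\sum_{a\in a_p(\nu)}a^k,
\]
and $b_\nu$ is supported on powers of primes $p\neq q$. This function is the usual one multiplied by finitely many factors $1-ap^{-s}$ with $|a|\le p^{1-\theta_d}$. There are at most $dd'$ of them at $q$. At a prime with conductor exponents $f,f'$ there are at most $d'f+df'$.

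The same applies to $L(s,\nu,\sym^2)$ and $L(s,\nu,\wedge^2)$. By Grbac \cite{Gr}, their usual completions are entire unless a twist of $\nu$ is self dual of the corresponding type. In that case they have one simple pole on each of the lines $\Re s=0,1$. For their functional equations and their boundedness in strips see \cite{CST,GS}.

Let $L(s)$ be any of these three functions, with $\nu'=\nu$ for the squares. It has no zero in $\Re s>1$, and at most one pole $s_*$ in $\Re s>0$. The convexity principle and the conductor bound of \cite{BH} give
\begin{equation}\label{eq:convex}
 L(s)\ll_{d,d'}\big(1+|s-s_*|^{-1}\big)\exp\big(O(d'\ell(\nu)+d\ell(\nu'))\big)
\end{equation}
for $|s|\le10$, where for the squares we require $\Re s\ge1/2$. The constant in the exponent is absolute. By Landau's lemma, for $|s-1|\le1/8$,
\begin{equation}\label{eq:landau}
 L(s)=\frac{e^{g(s)}}{s-s_*}\prod_{|\rho-1|\le1/4}(s-\rho),\qquad g'(s)\ll_{d,d'}\ell:=\ell(\nu)+\ell(\nu').
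\end{equation}
There are $O_{d,d'}(\ell)$ zeros in the product, and the factor $s-s_*$ is omitted if there is no pole. Take the logarithmic derivative of \eqref{eq:landau}, first for $\nu\times\tilde\nu$ and then for $\nu\times\tilde\nu'$, and use Cauchy's inequality. For $0<x\le1/8$ and the zeros of $L(s,\nu\times\tilde\nu')$, we get
\begin{equation}\label{eq:count}
 \sum_m\frac{|b_\nu(m)|^2\log m}{m^{1+x}}+\sum_\rho\Re\frac1{1+x-\rho}\ll_{d,d'}\frac1x+\ell,\qquad
 \#\{|\rho-1|\le x\}\ll_{d,d'}1+x\ell .
\end{equation}

Let $\fF(B)$ be the set of $\nu$ of rank at most $B$ with $C(\nu)\le q^B$. We use three known zero-free regions; see also \cite[\S1]{Th}. The first and third apply to complex zeros after twisting.
\begin{itemize}
\item[(Z1)] A real zero $\beta$ of $L(s,\nu\times\tilde\nu')$ has $1-\beta\gg_{d,d'}(C(\nu)C(\nu'))^{-2(d+d')}$ \cite{Br}.
\item[(Z2)] A zero $\rho$ of $L(s,\nu\times\tilde\nu)$ with $1-\Re\rho\le c_d/\log(C(\nu)(3+|\Im\rho|))$ is real \cite{HT}.
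\item[(Z3)] There is $c(B)>0$ such that at most one pair $(\nu,\beta)$ has $\nu\in\fF(B)$, $1-c(B)/\cL\le\beta<1$ and $L(\beta,\nu)=0$. This is the Landau--Page theorem, proved with the auxiliary representation $1\boxplus\nu\boxplus\nu'$ \cite{HR}.
\end{itemize}

Give the set of all $\nu$ the measure $dt/2\pi$ on each twist class. Let $\fX_j$ be the space of $\tau=\nu_1\boxplus\dots\boxplus\nu_r$ of total rank $j$, with $r$ arbitrary and $d\tau=d\nu_1\cdots d\nu_r/r!$. Put $\ell(\tau)=\sum\ell(\nu_i)$. We also allow sums $\tau=\boxplus\,\nu_i\ab^{s_i}$ with complex $s_i$. Their L-functions are defined multiplicatively, and
\[
 L^*(\tau)=\prod_i\operatorname*{Res}_{s=1}L(s,\nu_i\times\tilde\nu_i)\prod_{i\ne k}L(1+s_i-s_k,\nu_i\times\tilde\nu_k).
\]
The point of the next lemma is that the exponent is linear in $j$.

\begin{lemma}\label{lem:mass}
For $\lambda\ge1$, the integral of $1+|L^*(\tau)|^{-1}$ over the $\tau\in\fX_j$ with $\ell(\tau)\le\lambda$ is $\ll_je^{O(j\lambda)}$. The constant in the exponent is absolute.
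\end{lemma}

\begin{proof}
We first count the twist classes of rank $d$ that contain a $\nu$ with $\ell(\nu)\le\lambda$, as in Duke--Kowalski \cite{DK}. Let $Y=e^{Cd\lambda}$ with $C$ large. Let $V\ge0$ be a smooth cutoff to $[Y/2,2Y^{3/2}]$, equal to $1$ on $[Y,Y^{3/2}]$. Attach to $\nu$ the vector with entries $V(m)^{1/2}\prod_ps_{\mu_p}(a_p(\nu))$. Here $s_\mu$ is the Schur function, the index is a family of partitions $(\mu_p)_{p\ne q}$, and $m=\prod p^{|\mu_p|}$.

These vectors lie in a space of dimension $O(Y^{3/2})$. Each has norm at least $1$, as we see by taking a rectangular partition with $d$ rows at the least unramified prime. By Cauchy's identity and \eqref{eq:convex} on $\Re s=-1$, vectors from different classes have inner product $\ll_dY^{-4/5}$. For $H$ such vectors, normalized, the inequality $(\tr)^2\le\operatorname{rank}\cdot\tr(\text{square})$ for the Gram matrix gives $H^2\ll_d Y^{3/2}(H+H^2Y^{-8/5})$. Hence $H\ll_dY^{3/2}$. Since $|t|\le C(\nu)C(\nu\ab^{it})$, the domain of integration is covered by $\ll_je^{O(j\lambda)}$ unit cubes.

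Fix a cube. Let $\xi_i\le1/8$ be maximal such that no $L(s,\nu_i\times\tilde\nu_k)$ vanishes in $|s-1|<\xi_i$, and put $x_i=\xi_i/(4\lambda)$. We have $\prod_{i,k}L(1+x_i+x_k,\nu_i\times\tilde\nu_k)\ge1$, because its logarithm is a sum of squares. So \eqref{eq:landau} gives $|L^*(\tau)|\gg_j\prod x_i$.

Order the $\nu_i$ by increasing $\ell(\nu_i)$ at the centre of the cube. By (Z1), the pairs with $k\le i$ contribute at most $e^{O(j\ell(\nu_i))}$ to $1/\xi_i$. The pairs with $k>i$ contribute at most $\sum_\rho|1-\rho|^{-1}$. By (Z1) again, the integral of this over the twist of $\nu_i$ is $\ll_j\lambda^2$. Integrating over $\nu_1,\nu_2,\dots$ in this order proves the lemma.
\end{proof}

\subsection{The admissible primes}\label{ss:primes}

Let $B(n)\to\infty$ so slowly that $c(B(n))\ge6/\sqrt n$ for large $n$. Put
\[
 \eta_0=1/(\sqrt n\,\cL).
\]

\begin{definition}
A prime $q\equiv(-1)^n\pmod4$ lies in $\cP_n$ if no $L(s,\nu)$ with $\nu\in\fF(B(n))$ vanishes on $[1-3\eta_0,1)$.
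\end{definition}

Suppose that $q$ is excluded by a zero $1-b$. By (Z3), every prime $q'\equiv(-1)^n\pmod 4$ with $3/\sqrt n<b\log q'\le c(B(n))$ lies in $\cP_n$. This range contains an interval $(x,x^2]$ with $x\ge q$. So $\cP_n$ has relative upper density one. If there are no Landau--Siegel zeros in any rank and $B(n)$ grows slowly enough, then no large prime is excluded.

\subsection{Averages over the orthogonal group}

For multisets $\bx,\by$ of $m$ complex numbers, with $|y|<1$ for $y\in\by$, put
\begin{gather*}
 \cR_p(\bx,\by;F_p)=\E_p\Big(F_p(g)\frac{\prod_{x\in\bx}\det(1-xg)}{\prod_{y\in\by}\det(1-yg)}\Big),\\
 \cR(\bx,\by)=\frac{\prod_{i,k}(1-x_iy_k)}{\prod_{i<k}(1-x_ix_k)\prod_{i\le k}(1-y_iy_k)} .
\end{gather*}
We omit $F_p$ when it is $1$. The ratios theorem \cite[Theorems 4.2 and 4.3]{CFZ} can be written as
\begin{equation}\label{eq:CFZ}
 \frac{\cR_p(\bx,\by)}{\cR(\bx,\by)}=1+\sum_{\emptyset\ne I\subset\{1,\dots,m\}}\pm\prod_{i\in I}\Big(x_i^{2n-1}\prod_{y\in\by}\frac{x_i-y}{1-x_iy}\prod_{k\notin I}\frac{1-x_ix_k}{x_i-x_k}\Big).
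\end{equation}
When $\chi(p)=-1$, we use here that the eigenvalues other than $\pm1$ are distributed as in $\mathrm{USp}(2n-2)$. There are no poles at $x_i=x_k$, so \eqref{eq:CFZ} is holomorphic wherever all $x_iy_k\ne1$. The same holds for $\cR_p(\bx,\by;F_p)/\cR(\bx,\by)$, because $F_p$ can be produced by taking Taylor coefficients in further variables.

Suppose that $m\le n/2$, $\sigma\ge0$ and $\theta>0$, and that $|x_i|\le p^{-\sigma-\theta}$ and $|y_i|\le p^{\sigma-\theta}$. Then
\begin{equation}\label{eq:local}
 \cR_p(\bx,\by)/\cR(\bx,\by)=1+O_{m,\theta}\big(p^{-n(\sigma+\theta/2)}\big).
\end{equation}
Indeed, by the maximum principle we may place the $x_i$ on circles with evenly spaced radii between $p^{-\sigma-\theta}$ and $u=2^{\theta/2}p^{-\sigma-\theta}$. Each bracket in \eqref{eq:CFZ} is then $O_{m,\theta}(u^{2n-2m})$.

\section{The Petersson formula in large rank}\label{sec:PTF}

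For $\tau=\boxplus\,\nu_i\ab^{s_i}$ put $\bx_p=p^{-1/2}a_p(\tau)$ and $\by_p=p^{-1/2}a_p(\tilde\tau)$. Define
\begin{gather*}
 \gamma(\tau)=\gamma(\tfrac12,\Pi_\infty\times\tau_\infty)\,\gamma(\tfrac12,\Pi_q\times\tau_q)\prod_{p\ne q}\epsilon(\tfrac12,\Pi_p\times\tau_p),\\
 I_0(\tau)=\gamma(\tau)\frac{L(1,\tilde\tau,\sym^2)L(1,\tau,\wedge^2)}{L^*(\tau)},\qquad
 I_F(\tau)=I_0(\tau)\prod_{p\ne q}\frac{\cR_p(\bx_p,\by_p;F_p)}{\cR(\bx_p,\by_p)} .
\end{gather*}
Here $F=\prod F_p$, and we extend $I_F$ linearly. The factor $\gamma(\tau)$ is the same for all $\Pi\in H_n(q)$.

\begin{theorem}\label{thm:PTF}
There are an absolute constant $B_0$ and linear forms $T_j$ on Hecke polynomials such that $\E^hF=\E F+\sum_{j=1}^{n-1}T_j(F)$ and the following hold.
\begin{enumerate}
\item[(i)] If $F$ has length at most $q^{jn/2}$, then $T_j(F)\ll_nq^{-n^3}\|F\|$.
\item[(ii)] If $B_0j/n\le\sigma\le1/10$, then $T_j(F)=\int_{\fX_j}I_F(\tau\ab^\sigma)\,d\tau$, and
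\begin{equation}\label{eq:I0}
 \int_{\fX_j}|I_0(\tau\ab^\sigma)|\,e^{n\sigma\ell(\tau)/2}\,d\tau\ll_n1 .
\end{equation}
\end{enumerate}
\end{theorem}

In particular $\E^h1=1+o(1)$. In the proof we fix one of $\pi_q$, $\pi_q^c$.

\subsection{The Bruhat cells}

For an invertible matrix $g$ over a local field, let $|g|$ be the infimum of $\max(\|ug\|,\|(ug)^{-1}\|)$ over $u$ in the maximal unipotent subgroup. The asymptotics of Whittaker functions are governed by the leading exponents of the representation \cite[\S15.2]{Wa}. For discrete series these exponents grow with the regularity of the parameter \cite{Mi}. So every smooth Whittaker function of $\pi_\infty$ is $\ll|g|^{-D}$, and our assumption on the weight lets us take $D$ as large as we like in terms of $n$. Fix such a function $W_\infty$ with $W_\infty(1)=1$.

For $p\ne q$, let $W_{p,g}$ be the spherical Whittaker function with Satake class $g$ and value $1$ at the identity. Put $W_p=\E_p(F_p(g)W_{p,g})$. By the Casselman--Shalika formula and the orthogonality of characters, $W_p$ is supported on $NK_p$ when $F_p=1$. In general it is the image of that function under the Hecke operator $F_p$. Let $W=\prod_vW_v$.

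The Poincar\'e series $\sum_{\xi\in\pm N(\Q)\backslash G(\Q)}W(\xi g)$ converges absolutely to a cusp form of type $\pi_\infty\otimes\pi_q$. Unfolding its inner products with cusp forms shows that its Whittaker coefficient at the identity is $\E^hF$.

We compute the same coefficient by the Bruhat decomposition. As usual, only the double cosets of $w_0w_Mz$ contribute. Here $M$ is a standard Levi subgroup, $w_0$ and $w_M$ are suitable representatives of the long Weyl elements, and $z$ is central in $M(\Q)$. Write $M=M'\times\mathrm{SO}(2n-2j)$ with $M'\subset\GL_j$, and let $T_j(F)$ collect the terms with a given $j$. The term $j=0$ is $W(1)=\E F$.

On the cells in $T_j$, the lower left $j\times j$ minor $\Delta$ is a nonzero rational number. On the support of $W$ we have $|\Delta|_q\le q^{-j(2n-1-j)}\le q^{-jn}$ and $|\Delta|_p\le p^{\deg F_p}$. Under the hypothesis of (i), the product formula gives $|\Delta|_\infty\ge q^{jn/2}$, and so $|g|_\infty\gg q^{n/2}$. The finite part of $W$ is $\ll q^{O_n(1)}\|F\|$ and is supported on elements of height $q^{O_n(1)}$. The number of cosets of adelic height at most $Y$ is $Y^{O_n(1)}$. Taking $D$ large proves (i).

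Now let $j\le n/4$. Let $U_j$ be the unipotent radical of the stabilizer of $\langle e_1,\dots,e_j\rangle$, with modulus character $\delta_j$. Let $w_j$ send $e_i$ to $\pm e_{i-j-1}$ for $1\le i\le j$, with alternating signs, and fix the middle basis vectors except for a sign on $e'$. Put
\begin{equation}\label{eq:f}
 f(g)=\delta_j(g)^{1/2}|\det g|^{-1/2}\int_{U_j(\A)}W(w_jgu)\psi^{-1}(u)\,du,\qquad g\in\GL_j(\A).
\end{equation}
Modulo $\pm1$, the representatives in $T_j$ are $w_j$ times the corresponding representatives for $\GL_j$. Hence $T_j(F)$ is the Whittaker coefficient at the identity of
\[
 P(g)=|\det g|^{\sigma_0}\sum_{\xi\in N_j(\Q)\backslash\GL_j(\Q)}f(\xi g),
\]
for any $\sigma_0$. Here $N_j$ is the maximal unipotent subgroup of $\GL_j$.

The last $j$ rows of $x=w_jgu$ are $g\,(I_j,*,*)$ up to signs, and the stars determine $u$. So at every place
\[
 |\det g|\ll|x|^j,\qquad \max(|g|,\|u\|)\ll\big(|x|\max(1,|\det g|^{-1})\big)^{O_n(1)},
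\]
with constant $1$ at almost all places. Choose $\sigma_0$ large in terms of $n$, and then $D$ much larger. Then $W(w_jgu)|\det g|^{\sigma_0}$ decays like a large power of the adelic height of $(g,u)$. Differentiating in $g$, or passing to a congruence subgroup under which the integrand is invariant, costs a bounded power of $\|u\|$. Thus $P$ has finite weighted adelic Sobolev norms of as large an order as we need. Its spectral expansion therefore converges absolutely, and its inner products with Eisenstein series may be unfolded.

\subsection{A local identity}

Fix a place $v$. Let $\tau_v$ be a unitary generic representation of $\GL_j(\Q_v)$ twisted by $|\det|^s$, with $\Re s=\sigma_0$. Let $W'$ lie in its $\psi^{-1}$-Whittaker model. Let $\bar X$ be the group of matrices $\left(\begin{smallmatrix}I_j&0\\x&I\end{smallmatrix}\right)$ in $\GL_{n-1}\subset G$. Let $U^0\subset U_j$ be the subgroup fixing $e_{j+1},\dots,e_n$. Put
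\begin{align*}
 Z(W_v)&=\int_{N_j\backslash\GL_j}\int_{\bar X}W_v(gx)\,W'(g)\,\delta_j(g)^{-1/2}|\det g|^{1/2}\,dx\,dg,\\
 Z^*(W_v)&=\int_{N_j\backslash\GL_j}\int_{U^0}W_v(w_jgu)\,W'(g)\,\delta_j(g)^{1/2}|\det g|^{-1/2}\,du\,dg.
\end{align*}
The Rankin--Selberg integrals for $G\times\GL_j$ pair $W_v$ with a section induced from $\tau_v$ on the special orthogonal group of $\langle e_{\pm1},\dots,e_{\pm j},e'\rangle$. For a section concentrated at the identity one gets $Z$. For its image under the intertwining operator one gets $Z^*$. So the local functional equation \cite{Ka}, for $W_v$ in the Whittaker model of an irreducible $\pi_v$, reads
\begin{equation}\label{eq:LFE}
 Z^*(W_v)=\Gamma_vZ(W_v),\qquad\Gamma_v=c_v\,\frac{\gamma(\frac12,\pi_v\times\tau_v)}{\gamma(0,\tau_v,\sym^2)} .
\end{equation}
The normalizing factor $c_v$ is a product of central characters and absolute values at fixed rational numbers, and of Weil indices. The product of the $c_v$ over all places is $1$.

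Let $v\in S$. Both integrals then converge absolutely, by the decay of $W_v$. For $j<m\le n$ and $z\in\langle e_1,\dots,e_j\rangle$, let $y_m(z)\in U_j$ be the elementary transformation with $e_m\mapsto e_m+z$. Every element of $U_j$ is uniquely $u^0y_n(z_n)\cdots y_{j+1}(z_{j+1})$ with $u^0\in U^0$. Apply \eqref{eq:LFE} to the right translate of $W_v$ by $y_n(z_n)\cdots y_{j+1}(z_{j+1})$, and integrate against $\psi^{-1}$ over $z_n,\dots,z_{j+1}$ in this order.

The left side converges absolutely to $\int f_vW'$. On the right side, translation by $y_n(z)$ multiplies the integrand by $\psi(x_{n-1}\cdot z)$, where $x_{n-1}$ is the last row of $x$. Fourier inversion sets this row equal to zero. The next integrations remove the other rows of $x$ in turn. The final one sets the last row of $g$ equal to $(0,\dots,0,1)$. With $P_j$ the mirabolic subgroup, we obtain
\begin{equation}\label{eq:Kir}
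 \int_{N_j\backslash\GL_j}f_vW'=\int_{N_j\backslash P_j}\kappa_vW',\qquad\kappa_v=\Gamma_vW_v\,\delta_j^{-1/2}|\det|^{-1/2}.
\end{equation}
In particular $\kappa_v(1)=\Gamma_v$.

Let $v=p\notin S$, and let $W'|_{P_j}$ have compact support modulo $N_j$. Integrate the $z_m$ over successively larger lattices. The same computation turns $Z(W_{p,g})$ into a finite sum over $N_j\backslash P_j$, uniformly in $g$. For $\Re s$ very negative, the integral of $W_{p,g}$ against the intertwined section converges uniformly in $g$. There we may multiply \eqref{eq:LFE} by $F_p(g)$ and apply $\E_p$.

The resulting identity for $W_p$ is rational in $p^{-s}$. Continue it to $\Re s=\sigma_0$, and let the lattices grow. This gives \eqref{eq:Kir}, where $\kappa_p(1)$ is the continuation of $\E_p(F_p\Gamma_p)$. That is,
\[
 \kappa_p(1)=c_p\,\epsilon(\tfrac12,\Pi_p\times\tau_p)\,\cR_p(\bx_p,\by_p;F_p)\big/\gamma(0,\tau_p,\sym^2).
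\]

\subsection{The spectral expansion}

Only the generic spectrum $\fX_j$ contributes to the Whittaker coefficient of $P$. Use Tamagawa measures. The inner product on $\tau\in\fX_j$ is $L^*(\tau)$ times the product of the local forms $\int_{N_j\backslash P_j}W_1\overline{W_2}$, where the form at $p\notin S$ is divided by $L_p(1,\tau\times\tilde\tau)$. This is due to Jacquet and Shalika for cusp forms; for Eisenstein series see \cite[\S2.2 and Appendix A]{FLO}.

The Kirillov model contains all test functions on $N_j\backslash P_j$ \cite{Ja}. So \eqref{eq:Kir} identifies the local components of $P$ in that model, and their values at the identity are the $\kappa_v(1)$. Therefore $T_j(F)$ is the integral over $\tau\in\fX_j\ab^{\sigma_0}$ of
\[
 L^*(\tau)^{-1}\,\kappa_\infty(1)\,\kappa_q(1)\prod_{p\ne q}L_p(1,\tau\times\tilde\tau)\,\kappa_p(1).
\]
Now $\cR(\bx_p,\by_p)=L_p(1,\tilde\tau,\sym^2)L_p(1,\tau,\wedge^2)/L_p(1,\tau\times\tilde\tau)$. Also, the global functional equation gives
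\[
 \prod_{v\in S}\frac1{\gamma(0,\tau_v,\sym^2)}\prod_{p\ne q}\frac{L_p(1,\tilde\tau,\sym^2)}{\gamma(0,\tau_p,\sym^2)}=L(1,\tilde\tau,\sym^2).
\]
This proves the formula in (ii) with $\sigma=\sigma_0$.

\subsection{Moving the contour}

Let $\tau\in\fX_j$. We claim that $I_F(\tau\ab^s)$ is holomorphic for $B_0j/n\le\Re s\le\sigma_0$. The Euler product is holomorphic and bounded there by \eqref{eq:local}. The factor $\gamma(\frac12+s,\Pi_q\times\tau_q)$ is an exponential, since $\Pi_q$ is supercuspidal and $j<2n$. Two possible sources of poles remain for each constituent $\nu$.

First, the completion of $L(1-2s,\tilde\nu,\sym^2)$ has a pole on $\Re s=1/2$ if a twist of $\nu$ is orthogonal. The parameter of that twist at $q$ is then orthogonal too \cite[Theorem 1.4.2]{Ar13}. So the pole is cancelled when the Euler factor at $q$ is removed.

Second, a constituent $D_l\ab^u$ of $\nu_\infty$, with $l\in\frac12\mathbb Z$ close to some $k_i$, gives the gamma factor simple poles at $s+u\in\frac12+|k_i-l|+\mathbb Z_{\ge0}$. Since the weights are far apart, at most one $k_i$ matters. But $\sym^2D_l$ contains $\operatorname{sgn}^{2l}$, whose L-factor at $1-2s-2u$ has poles at all these points. So they are cancelled by trivial zeros of $L(1-2s,\tilde\nu,\sym^2)$. This proves the claim.

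If $\tau_p$ has conductor exponent $f_p$, then $\Pi_p\times\tau_p$ has exponent $2nf_p$ for $p\ne q$. At $q$, the parameter of $\Pi_q$ has slope $1/2n$, while the nonzero slopes of $\tau_q$ are at least $1/j$. Hence the exponent at $q$ is at least $\max((2n+1)j,\,2nf_q)$. Stirling's formula and \eqref{eq:convex} now give
\[
 I_0(\tau\ab^\sigma)\ll_n\exp\big(-n\sigma\ell(\tau)+O(j\ell(\tau))\big)\,|L^*(\tau)|^{-1}
\]
for $\sigma$ as in (ii). Near the cancelled poles this follows from the maximum principle. For large $B_0$, lemma \ref{lem:mass} yields \eqref{eq:I0}.

Finally, let $t=\Im s\to\infty$ in the strip. The gamma factor is $O(|t|^{-2nj\Re s})$, and the L-functions are $|t|^{O(j^2(1+\Re s))}$. So we may move the central variable from $\sigma_0$ to $\sigma$. This proves theorem \ref{thm:PTF}. \qed

\section{Zeros of Rankin--Selberg L-functions}\label{sec:zeros}

Let $\dist(\nu,\nu')$ be the distance from $s=1$ to the nearest zero of $L(s,\nu\times\tilde\nu')$. It is symmetric, and it is $1$-Lipschitz under twisting. In this section constants may depend on $B$.

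\begin{lemma}\label{lem:zeros}
There is $\eta_1>0$ such that the following hold for $1/\cL\le\eta\le\eta_1$ and $\nu_0\in\fF(B)$.
\begin{enumerate}
\item[(i)] The set of $\nu\in\fF(B)$ with $\dist(\nu_0,\nu)\le\eta$ has measure $\ll\eta e^{O(\eta\cL)}$.
\item[(ii)] Let $\nu_1,\nu\in\fF(B)$. Suppose that $\dist(\nu_0,\nu)\le\eta$ and that $\nu$ is a twist of neither $\nu_0$ nor $\nu_1$. Then every zero $\rho$ of $L(s,\nu_0\times\tilde\nu_1)$ with $|\Im\rho|\le q^{3B}$ has $1-\Re\rho\gg\eta e^{-O(\eta\cL)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h=4\cdot10^6\eta$ and $K=\lceil C\eta\cL\rceil$, with $C$ large. Let $K\le k\le2K$, and let $\tau,\tau'$ be unitary with at most two constituents. Apply the operator $\frac{(-\eta)^k}{k!}\frac{d^k}{ds^k}\big|_{s=1+\eta}$ to
\[
 \log\frac{L(s,\tau\times\tilde\tau')}{L(s+h,\tau\times\tilde\tau')}\qquad\text{and to}\qquad\frac{L(s,\tau\times\tilde\tau')}{L(s+h,\tau\times\tilde\tau')},
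\]
and call the results $\langle\tau,\tau'\rangle$ and $[\tau,\tau']$. Thus
\[
 \langle\tau,\tau'\rangle=\sum_mb_\tau(m)\overline{b_{\tau'}(m)}\,\frac{1-m^{-h}}{m^{1+\eta}}\,\frac{(\eta\log m)^k}{k!}
\]
is a positive semidefinite kernel. Expanding the exponential and using the Schur product theorem, we see that $[\ ,\ ]-\langle\ ,\ \rangle$ is positive semidefinite as well. Since $1-m^{-h}\le h\log m$, \eqref{eq:count} with $x=\eta/2$ gives $\langle\nu,\nu\rangle\le3^k$.

Suppose that $L(s,\tau\times\tilde\nu)$ has a zero within $\eta$ of $1$ and no pole within $2h$ of $1$. Then
\begin{equation}\label{eq:detect}
 |\langle\tau,\nu\rangle|\ge200^{-k}\qquad\text{for some }k\in[K,2K].
\end{equation}
Indeed, by \eqref{eq:landau} and \eqref{eq:count},
\[
 -k\langle\tau,\nu\rangle=\sum_{|\rho-1|\le1000\eta}\Big(\frac\eta{1+\eta-\rho}\Big)^k+O(500^{-k}).
\]
The sum has at most $K$ terms, and one of its bases has modulus at least $1/2$. Tur\'an's second main theorem \cite[Proposition 2.1]{Th} gives a $k\in[K,2K]$ for which the sum has modulus at least $100^{-k}$.

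In the disc $|s-1-\eta|\le h/2$ we have $|s-\rho|\le|s+h-\rho|$ for every zero. So, apart from its polar factor, $L(s)/L(s+h)$ is at most $e^{O(h\cL)}\le2^k$ there. Cauchy's estimate on circles of radii $h/2$ and $\eta/2$ gives
\[
 [\nu,\nu']\ll10^{-6k}\ \text{ if there is no pole within $2h$ of $1$},\qquad[\nu,\nu]\ll4^k .
\]

To prove (i), discard the twists $\nu_0\ab^{it}$ with $|t|\le2h$. From the remaining set, choose a maximal subset whose members in each twist class are more than $2h$ apart. Suppose that $H$ of them satisfy \eqref{eq:detect} with $\tau=\nu_0$ and the same $k$. The norm of their Gram matrix for $\langle\ ,\ \rangle$ is at most that for $[\ ,\ ]$. Hence
\[
 H\,200^{-2k}\ll3^k\big(4^k+H\,10^{-6k}\big).
\]
This gives $H\ll10^{6k}$, and (i) follows.

To prove (ii), put $x=1-\Re\rho$. We may assume that $x\cL$ is small. If $\nu_1$ is a twist of $\nu_0$, let $\tau=\nu_0$ and $r=1$. Otherwise let $\tau=\nu_0\boxplus\nu_1\ab^{-i\Im\rho}$ and $r=2$. In both cases $L(s,\tau\times\tilde\tau)$ has its only pole at $1$, of order $r$, and has a zero of order at least $r$ at $1-x$. For $r=1$ this uses (Z2). So the quotient defining $[\tau,\tau]$ is $(1+x/(s-1))^r$ times a function that is holomorphic and $O(2^k)$ in the disc. By \eqref{eq:detect} and Cauchy's inequality,
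\[
 200^{-2k}\le3^k[\tau,\tau]\ll3^k\big(10^{-6k}+4^kx/\eta\big).
\]
Thus $x\gg10^{-6k}\eta$.
\end{proof}

\section{Mollified moments near the central point}\label{sec:near}

\subsection{Choosing the mollifier}

Let $A\ge2$ and $X=Q^A$. Fix a smooth probability density $\phi$ supported in $[1,2]$, and put
\[
 \Phi(z)=\frac1z\int\phi(y)X^{yz}\,dy,\qquad V(m)=\frac1{2\pi i}\int_{(1)}\Phi(z)m^{-z}\,dz .
\]
Then $V(m)=1$ for $m\le X$ and $V(m)=0$ for $m\ge X^2$. For every $C$ we have
\begin{equation}\label{eq:Phi}
 \Phi(z)\ll_C|z|^{-1}\max(X^{\Re z},X^{2\Re z})(1+|z|\log X)^{-C}.
\end{equation}
Write $1/L(s,\Pi)=\sum\mu_\Pi(m)m^{-s}$, and define $M(s,\Pi)=\sum\mu_\Pi(m)V(m)m^{-s}$.

Let $u,v\in\mathbb C^a$. For $I\subset\{1,\dots,a\}$, let $u^I$ be obtained from $u$ by changing the signs of the entries in $I$. With $\gamma(s)=\gamma(\ab^s)$, put
\begin{gather*}
 Z(u;v)=\frac{\prod_{l\le m}\zeta(1+u_l+u_m)\prod_{l<m}\zeta(1+v_l+v_m)}{\prod_{l,m}\zeta(1+u_l+v_m)},\\
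 R(u;v)=\sum_IZ(u^I;v)\prod_{l\in I}\gamma(u_l).
\end{gather*}
The poles of the terms of $R$ at $u_l=u_m$ cancel in pairs, and $R(u;u)=1$. The function $R$ is the prediction of the ratios conjecture \cite{CFZ}.

\begin{theorem}\label{thm:ratios}
Fix $a\ge1$, $A\ge2$ and $0<\delta\le1$. Let $n\ge n_0(a,A,\delta)$ and let $q\in\cP_n$ be large. Suppose that the numbers $\alpha_l\log Q$ and $\beta_l\log Q$ have real parts in $[\delta,1/\delta]$ and absolute values at most $U$, where $1\le U\le\cL^3$. Then
\[
 \E^h\prod_{l=1}^aL(\tfrac12+\alpha_l,\Pi)M(\tfrac12+\beta_l,\Pi)=R(\alpha;\beta)+O_{a,\delta}\big(U^{2a^2}e^{-A\delta/2}\big).
\]
\end{theorem}

The proof occupies the rest of this section. Until its last step, constants may depend on $a$, $A$ and $\delta$.

\subsection{Applying the Petersson formula}

We may insert $V(m)$ in the Dirichlet series of each $L(\frac12+\alpha_l,\Pi)$. By the functional equation, the error is smaller than any power of $1/q$. The product becomes a Hecke polynomial $F$ of length at most $X^{4a}$. By theorem \ref{thm:PTF}(i), we may discard the terms $T_j$ with $j>J=\lceil20aA\rceil$. For the others we take $\sigma=\sigma_1=B_1/n$, with $B_1$ a large constant.

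Adjoin the numbers $p^{-1/2-v_l}$ to $\bx_p$ and the numbers $p^{-1/2-u_l}$ to $\by_p$. Let $\cA$ be the product over $p\ne q$ of the resulting quotients $\cR_p/\cR$, and put
\begin{equation}\label{eq:I}
 I(\tau;u,v)=\cA\cdot I_0(\tau)\,Z(u;v)\prod_{l=1}^a\frac{L(1+u_l,\tilde\tau)\,L(1+v_l,\tau)}{L(1+u_l,\tau)\,L(1+v_l,\tilde\tau)} .
\end{equation}
All real parts below are at most $\theta_J/2$ in absolute value. So \eqref{eq:local} shows that $\cA$ is holomorphic and equals $1+O(e^{-cn})$. Mellin inversion gives
\begin{equation}\label{eq:mellin}
 \E^hF=\sum_{j=0}^J\int_{\fX_j}\int I(\tau\ab^{\sigma_1};u,v)\prod_l\Phi(u_l-\alpha_l)\Phi(v_l-\beta_l)\frac{du_l\,dv_l}{(2\pi i)^2}\,d\tau+o(1),
\end{equation}
where $\fX_0$ is a point. We use the lines
\[
 \Re u_l=\sigma_1+\Re\alpha_l+c_l/\log X,\qquad\Re v_l=\sigma_1+\Re\beta_l+1/\log X .
\]
The $c_l\in[1,2]$ are chosen so that the $\Re u_l$ differ pairwise by $\gg1/\log X$.

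On these lines the kernels $\Phi$ contribute $q^{O(1)}$. The standard L-functions and their reciprocals are $e^{o(\ell(\tau))}$, by Cauchy's inequality and \eqref{eq:convex}. By \eqref{eq:I0} and \eqref{eq:Phi}, we may therefore discard any part of the integral on which $\ell(\tau)>B_2\cL$, for a large constant $B_2$. We may also discard any part on which some $|\Im u_l|$ or $|\Im v_l|$ exceeds $q/2$.

In each twist class choose a member $\nu^\circ$ of least conductor. In the class of the trivial character this is $1$, and we call the members of that class \emph{trivial}. Write the constituents of $\tau\ab^{\sigma_1}$ as $\nu_i^\circ\ab^{s_i}$. Put $t_i=\Im s_i$ and $\nu_i=\nu_i^\circ\ab^{it_i}$. We restrict \eqref{eq:mellin} to the region
\begin{equation}\label{eq:box}
 \begin{gathered}
 C(\nu_i^\circ)\le q^{B_2},\qquad|t_i-\Im v_1|\le q^{3B_2},\\
 |\Im(u_l-v_1)|,\ |\Im(v_l-v_1)|,\ |\Im v_1|\le q .
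 \end{gathered}
\end{equation}
All the twists of cuspidal representations that now occur lie in $\fF(B)$ for a constant $B$. For large $n$ we have $B\le B(n)$. So none of our standard L-functions vanishes within $3\eta_0$ of the line $\Re s=1$ at the heights we use.

\subsection{Moving the contours}

We make three moves.

\emph{First}, move every $s_i$ to the right by $\eta_0$. Move the non-trivial constituents together, and then the trivial ones one at a time. The only denominators whose arguments change are standard L-functions, and they do not vanish. The only poles crossed are at $s_i=u_l$ with $\nu_i$ trivial.

At such a pole the number $p^{-1/2-u_l}$ occurs in both $\bx_p$ and $\by_p$. It cancels from $\cR_p$ and $\cR$, while $p^{-1/2+u_l}$ remains in $\by_p$. The residue of $\zeta(1+u_l-s_i)$ cancels the corresponding residue in $L^*$. So the pole contributes
\[
 \gamma(u_l)\,I(\tau';u^{\{l\}},v),
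\]
where $\tau'$ is the sum of the other constituents. This has no pole at $s_k=u_l$, and the process repeats. There are $r!/(r-|I|)!$ ways to assign distinct constituents to the elements of a set $I$, which matches the factor $1/r!$ in $d\tau$. Hence the integrand of \eqref{eq:mellin} is replaced by
\begin{equation}\label{eq:swapped}
 \sum_{I:\ |I|\le J-j}I(\tau\ab^{\sigma_1+\eta_0};u^I,v)\prod_{l\in I}\gamma(u_l).
\end{equation}

\emph{Second}, consider chains that start at $\nu_i$, pass through other constituents, and end at one of the characters $\ab^{i\Im v_l}$. The length of a chain is the sum of $\dist$ over consecutive members. Let $D_i$ be the least such length, or $\eta_1$ if that is smaller. We may assume that $\eta_1\le\theta_J/2$. The $D_i$ are Lipschitz functions of the imaginary parts, with bounded Lipschitz constant. They satisfy
\begin{equation}\label{eq:D}
 |D_i-D_k|\le\dist(\nu_i,\nu_k),\qquad3\eta_0\le D_i\le\dist(\nu_i,\ab^{i\Im v_l}).
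\end{equation}
The lower bound holds because the last link of a chain involves a standard L-function. Deform the contour linearly to
\[
 \Re s_i=\sigma_1+D_i/3 .
\]
By \eqref{eq:D}, no zero of a denominator is crossed, and there are no other poles. The Jacobian is bounded.

These two moves produce boundary terms on $|t_i-\Im v_1|=q^{3B_2}$, where $\ell(\tau)>B_2\cL$. By \eqref{eq:convex}--\eqref{eq:count} and (Z1), the function $I$ is $\ll_ne^{-B_1\ell(\tau)+O(\ell(\tau))}$ there. The constant in the exponent depends only on $a$ and $J$. So these terms are negligible if $B_1$, and then $B_2$, are large.

\emph{Third}, move all the variables $s_i,u_l,v_l$ together to the left by $\sigma_1$. The $D_i$, and all but the last condition in \eqref{eq:box}, depend only on differences of the variables. The denominators that change have their arguments in $\Re s>1$, and no numerator crosses the line $\Re s=1$. So no pole is met. The boundary terms at $|\Im v_1|=q$ are negligible by \eqref{eq:Phi}. We now have $\Re s_i=D_i/3$ and $\Re u_l,\Re v_l\asymp1/\log Q$.

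\subsection{The terms with $j\ge1$}

Let $U'=1+\log Q\cdot\max_l(|u_l|,|v_l|)$ and $D=\max D_i$, and put $\eta=\max(D,1/\cL)$.

\begin{claim}\label{claim}
Let $\tau=\boxplus\,\nu_i^\circ\ab^{s_i}$ lie on the final contour and have $r\ge1$ constituents. Then
\[
 I(\tau;u^I,v)\ll n^{O(1)}\,U'^{\,2a^2}\,Q^{-D/4}\,\eta^{-r}e^{O(\eta\cL)}.
\]
\end{claim}

\begin{proof}[Proof of claim \ref{claim}]
The local factors of $\gamma(\tau)$ have modulus one when all $\Re s_i=0$. Moving $s_i$ to the right gains at least $Q^{-\Re s_i}$ at $q$, and it loses at most $e^{O_n(\Re s_i)}$ at infinity. So $|\gamma(\tau)|\le Q^{-D/4}$.

Apart from $\cA$ and the $r$ residues in $L^*$, the other factors of \eqref{eq:I} are values $L(1+w)$ with $|\Re w|\le\eta$. We compare each of them with $L(1+2\eta+i\Im w)$. We compare each residue with $\eta L(1+2\eta,\nu_i\times\tilde\nu_i)$.

Consider a factor in the numerator. Each zero is closer to $1+w$ than to the comparison point. A pole is at distance $\gg1/\log Q$ from $1+w$. By \eqref{eq:landau}, the comparison costs at most $e^{O(\eta\cL)}\eta\log Q\ll ne^{O(\eta\cL)}$.

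Consider a factor in the denominator, or a residue, for which we take $w=0$. Put $s'=1+i\Im w$. A pole does no harm. By \eqref{eq:D} and the definition of $\cP_n$, we have $|1+w-\rho|\gg|s'-\rho|$ for all zeros. A zero with $|s'-\rho|\ge\eta$ costs a factor $1+O(\eta\Re(s'+\eta-\rho)^{-1})$. Any other zero costs $O(\eta/|s'-\rho|)$. By \eqref{eq:count}, the total cost is
\[
 e^{O(\eta\cL)}(1+\eta/\xi)^{O(1)},\qquad\xi=\min_\rho|s'-\rho|.
\]

We need a lower bound for $\xi$. For a standard L-function, $\xi\ge3\eta_0$. Otherwise the function is $L(s,\nu_i\times\tilde\nu_k)$ with both constituents non-trivial. If $D=\eta_1$, then $\xi\gg q^{-O(1)}$ by (Z1). If $D<\eta_1$, then a shortest chain from $\nu_i$ leaves the twist classes of $\nu_i$ and $\nu_k$ along a link of length at most $\eta$. Lemma \ref{lem:zeros}(ii) applies to this link and gives $\xi\gg\eta e^{-O(\eta\cL)}$. In every case the cost is $n^{O(1)}e^{O(\eta\cL)}$.

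It remains to bound the quotient of L-functions at the comparison points. Let $\tau_0=\boxplus\,\nu_i$. We have
\[
 |L(1+2\eta,\tilde\tau_0,\sym^2)L(1+2\eta,\tau_0,\wedge^2)|=|L(1+2\eta,\tau_0\times\tau_0)|.
\]
So the modulus of the quotient is the absolutely convergent product
\[
 \prod_{p\ne q}\big|\cR(\bx\cup\bx',\ \bar\bx\cup\by')\big|,\qquad
 \bx=p^{-1/2-\eta}a_p(\tau_0),\quad\bx'=\{p^{-1/2-v'_l}\},\quad\by'=\{p^{-1/2-u'_l}\}.
\]
Here $u'_l=\eta+i\Im u^I_l$ and $v'_l=\eta+i\Im v_l$. By \eqref{eq:local}, $\cR$ is a limit of averages over orthogonal groups of growing size. In these averages $\det(1-xg)/\det(1-\bar xg)$ has modulus one. So Cauchy's inequality bounds the square of the product by $Z(u',\bar u';v',\bar v')$. This has $4a^2$ zeta factors in its numerator, each $\ll1/\eta$. It has $4a^2$ in its denominator, each $\gg1/(\eta U')$. The claim follows.
\end{proof}

Suppose that $D\le\eta<\eta_1$. Then the constituents can be ordered so that each one has $\dist$ at most $\eta$ from an earlier one or from some $\ab^{i\Im v_l}$. By lemma \ref{lem:zeros}(i), the set of such $\tau$ has measure $\ll\eta^re^{O(\eta\cL)}$. For $\eta=\eta_1$ the same bound follows from lemma \ref{lem:mass}.

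We sum over dyadic ranges of $D\ge3\eta_0$, and integrate over $u,v$ using \eqref{eq:Phi}. For large $n$, the terms with $j\ge1$ contribute
\[
 \ll n^{O(1)}U^{2a^2}\sum_De^{-(n/2-O(1))D\cL}\ll U^{2a^2}e^{-\sqrt n}.
\]

\subsection{The term $j=0$}

The numerator of $Z(u^I;v)$ has $a^2$ factors, each $\ll\log Q$. Its denominator has $a^2$ factors, each $\gg(\log Q)/U'$. So $Z(u^I;v)\ll U'^{\,a^2}$, and for $j=0$ the sum \eqref{eq:swapped} is $R(u;v)+O(U'^{\,a^2}e^{-cn})$.

By the same count and the maximum principle, $R(u;v)\ll_{a,\delta}U'^{\,a^2}$ whenever the real parts of $u_l\log Q$ and $v_l\log Q$ lie in $[\delta/2,2/\delta]$. This bound does not depend on $A$. Move the variables $u_l-\alpha_l$ and $v_l-\beta_l$ in turn to the line with real part $-\delta/(2\log Q)$. The poles of the kernels $\Phi$ give $R(\alpha;\beta)$. By \eqref{eq:Phi}, the remaining integrals are $O_{a,\delta}(U^{a^2}e^{-A\delta/2})$. The earlier errors are smaller than $U^{2a^2}e^{-A\delta/2}$ once $n$ is large. This proves theorem \ref{thm:ratios}. \qed

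\section{Mollification in the whole triangle}\label{sec:away}

From now on we write $s=1/2+z/\log Q$ and $LM(s,\Pi)=L(s,\Pi)M(s,\Pi)$.

\begin{lemma}\label{lem:away}
Fix $T>0$ and $A\ge2$. Let $\Omega$ be the region $\Re z\ge1$, $\Re s\le2$, $|\Im z|\le T+\Re z$. If $n\ge n_0(A)$ and $q\in\cP_n$ is large, then
\[
 \E^h\sup_{s\in\Omega}|LM(s,\Pi)-1|\ll_Te^{-A/8}.
\]
\end{lemma}

\begin{proof}
Apply theorem \ref{thm:ratios} with $a=1,2$ and $\alpha=\beta$. On the line $\Re z=1/2$, for $|z|\le\cL^3$, it gives
\[
 \E^h|LM(s,\Pi)-1|^2\ll(1+|z|)^8e^{-A/4}.
\]
Put $g(z)=(LM(s,\Pi)-1)\,e^z(1+z)^{-6}e^{(s-1/2)^2}$. Apply Cauchy's formula to $g$ in the strip between $\Re z=1/2$ and $\Re s=4$.

On the right edge $LM-1\ll_nX^{-2}$ and $|e^z|=Q^{7/2}$, so this edge contributes $o(1)$. The part of the left edge with $|z|>\cL^3$ also contributes $o(1)$, by the convexity bound and the Gaussian factor. Hence $\E^h\sup_\Omega|g|\ll e^{-A/8}$. Finally, $|LM-1|\ll_T|g|$ on $\Omega$.
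\end{proof}

\section{Removing the harmonic weights}\label{sec:weights}

\begin{theorem}\label{thm:weights}
For every $\ve>0$ there is a constant $C(\ve)$, independent of $n$ and the weight, with the following property. For large $n$, for $q$ large in terms of $n$ and the weight, and for every subset $\mathcal B\subset H_n(q)$,
\[
 \frac{|\mathcal B|}{|H_n(q)|}\le\ve+C(\ve)\sum_{\Pi\in\mathcal B}\omega_\Pi .
\]
\end{theorem}

The proof uses three lemmas. Let $\E^{\rm Pl}$ be the product over $p\ne q$ of the spherical Plancherel measures. At $p$ this is the probability measure whose density with respect to $\E_p$ is proportional to $\det(1-p^{-1}\wedge^2g)^{-1}$.

\begin{lemma}\label{lem:trace}
If $F$ has length at most $q^{4/5}$, then $\sum_{\Pi}F(\Pi)=|H_n(q)|\,\E^{\rm Pl}F$. Moreover, with an absolute constant,
\begin{equation}\label{eq:LM}
 \frac1{|H_n(q)|}\ll\omega_\Pi\,L(1,\Pi,\wedge^2).
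\end{equation}
\end{lemma}

\begin{proof}
We apply the simple trace formula \cite[\S7]{Ar88} to $G$. At infinity, take the sum of the pseudo-coefficients of the discrete series lifting to $\Pi_\infty$. Its orbital integrals vanish away from the elliptic semisimple elements \cite{Ar89}. At $q$, take the sum of the idempotents of the characters of $\pm I^+$ that induce $\pi_q$ and $\pi_q^c$. Elsewhere take the Hecke operator $F=\prod F_p$, of length $m$.

Suppose that $\xi\in G(\Q)$ contributes. Then $|\tr\xi|\le2n$, and $m\tr\xi$ is an integer congruent to $\pm2nm$ modulo $q$. Since $4nm<q$, we get $\tr\xi=\pm2n$, and so $\xi=\pm1$.

On the spectral side, by \cite[Theorem 1.5.2]{Ar13}, each $\Pi\in H_n(q)$ contributes twice for each $c$-orbit of the discrete series in question. These discrete series all have the same formal degree. This gives the first assertion. It also shows that, up to an absolute constant factor, $|H_n(q)|$ equals
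\[
 N_0=\operatorname{vol}(G(\Q)\backslash G(\A))\deg(\pi_\infty)\deg(\pi_q).
\]

Let $\pi$ lift to $\Pi$ and be orthogonal to the cusp forms whose Whittaker functions vanish. The formula conjectured in \cite{LM}, and proved in \cite{LMM} for tempered $\pi_\infty$, states that
\[
 |W_\varphi(1)|^2=\frac{c_\pi\,L(n,\chi)\prod_{i<n}\zeta(2i)}{\operatorname{vol}(G(\Q)\backslash G(\A))\,L(1,\Pi,\wedge^2)}\int_{N(\Q_S)}\langle\pi(u)\varphi,\varphi\rangle\psi^{-1}(u)\,du .
\]
Here $c_\pi$ is a power of $2$, and it is $\asymp1$ because $\Pi$ is cuspidal. Apply the formula to the translates of $\varphi$, and integrate over $N(\Q_S)\backslash G(\Q_S)$. Schur orthogonality gives $\omega(\pi)\asymp1/(N_0L(1,\Pi,\wedge^2))$, which proves \eqref{eq:LM}.
\end{proof}

Let $c_1=1/(80B_0)$ and $y=q^{c_1n^2}$. Put $w(m)=(1-\log m/\log y)^2$, and define
\[
 S_1=\sum_{p^k\le q^{1/5}}\frac{w(p^k)\tr\wedge^2g_p^k}{kp^k},\qquad
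 S_2=\sum_{\substack{q^{1/5}<p\le y\\p\ne q}}\frac{w(p)\tr\wedge^2g_p}{p}.
\]
The next inequality is of the type used by Li \cite{Li}.

\begin{lemma}\label{lem:upper}
We have $\log L(1,\Pi,\wedge^2)\le S_1+S_2+O(1)$, with an absolute constant.
\end{lemma}

\begin{proof}
The complete exterior square L-function is entire, and its conductor is at most $q^{2n^2}$. Let $\Lambda_\Pi(m)$ be the coefficients of $-L'/L(s,\Pi,\wedge^2)$. For $Y>0$, the Laplace transform of $(1-x/Y)_+$ has non-negative real part in the right half-plane. So we may drop the zeros in the explicit formula. Uniformly for $1<\sigma\le2$, this gives
\[
 \sum_m\frac{\Lambda_\Pi(m)}{m^\sigma}\Big(1-\frac{\log m}Y\Big)_+\le n^2\cL+O_n(1).
\]
The function $\big(1-(1-x/\log y)_+^2\big)/x$ is convex and decreases from $2/\log y$ to $0$. It is therefore a positive combination of the functions $(1-x/Y)_+$, with total mass $2/\log y$. Letting $\sigma\to1$, we get
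\[
 \log L(1,\Pi,\wedge^2)\le\sum_{m\le y}\frac{\Lambda_\Pi(m)w(m)}{m\log m}+\frac2{c_1}+o(1).
\]
By temperedness, the terms missing from $S_1+S_2$ contribute $o(1)$.
\end{proof}

\begin{lemma}\label{lem:S}
We have $\E^{\rm Pl}S_1^2\ll1$ with an absolute constant, and $\E^hS_2^2\to0$ as $q\to\infty$.
\end{lemma}

\begin{proof}
We have $\det(1-p^{-1}\wedge^2g)^{-1}=\sum_\mu p^{-|\mu|/2}s_\mu(g)$, where $\mu$ runs over the partitions with even columns. Its mean is $L_p(n,\chi)\prod_{i<n}\zeta_p(2i)\ge1/2$. Every Schur function has mean $0$ or $\pm1$ under $\E_p$. By the Murnaghan--Nakayama rule, $s_\mu\cdot(\tr\wedge^2g^k)^2$ is a combination of Schur functions whose coefficients have absolute sum $O((|\mu|+k)^4)$. Hence $\E^{\rm Pl}(\tr\wedge^2g_p^k)^2\ll k^4$. Similarly $\E^{\rm Pl}\tr\wedge^2g_p\ll1/p$, because $\E_p\tr\wedge^2g=0$. Since the primes are independent, the first assertion follows.

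Now let $F=S_2^2$. It has length at most $y^4$, and $\|F\|\ll_n1$. Also $\E F\ll\sum_{p>q^{1/5}}p^{-2}=o(1)$. For $j\ge8c_1n$, the term $T_j(F)$ is negligible by theorem \ref{thm:PTF}(i).

For smaller $j$ we use part (ii) with $\sigma=1/10$. Note that $\tr\wedge^2g$ is the coefficient of $x^2$ in $\det(1-xg)$. Adjoining $x$ to $\bx_p$, and $0$ to $\by_p$, multiplies $\cR$ by
\[
 \prod_{y'\in\by_p}(1-xy')\Big/\prod_{x'\in\bx_p}(1-xx').
\]
So Cauchy's formula and \eqref{eq:local} give, at $\tau\ab^{1/10}$,
\[
 \frac{\cR_p(\bx_p,\by_p;\tr\wedge^2)}{\cR(\bx_p,\by_p)}\ll_n\frac{|b_\tau(p)|^2+|b_\tau(p^2)|}{p^{4/5}}+\frac1p .
\]
In the same way, the quotient for $(\tr\wedge^2)^2$ is $\ll_np^{1/2}$. By \eqref{eq:count} and Cauchy's inequality, we deduce that $I_F\ll_n\ell(\tau)^2|I_0|$. Since $\ell(\tau)\ge\cL$, \eqref{eq:I0} gives $T_j(F)=o(1)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:weights}]
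The length of $S_1^2$ is at most $q^{4/5}$. By lemmas \ref{lem:trace} and \ref{lem:S}, we have $S_1\le C\ve^{-1/2}$ for all but a proportion $\ve/2$ of $H_n(q)$. For the remaining forms, \eqref{eq:LM} and lemma \ref{lem:upper} give $1/|H_n(q)|\ll_\ve\omega_\Pi e^{S_2}$. Since $S_2\ll_n1$, those with $S_2>1$ make up a proportion $\ll_{n,\ve}\E^hS_2^2=o(1)$. Summing over the other members of $\mathcal B$ proves the theorem.
\end{proof}

\section{Proof of theorem \ref{thm:KS}}\label{sec:KS}

Let $\Lambda(s,\Pi)=Q^{s/2}L(s,\Pi_\infty)L(s,\Pi)$, and consider the even entire function
\[
 \Xi(z)=\frac{\Lambda(\frac12+z/\log Q,\Pi)}{\Lambda(\frac12+1/\log Q,\Pi)} .
\]
Let $A=A(n)\to\infty$ so slowly that theorem \ref{thm:ratios} applies for all $a\le A$ and all $\delta=1/m$ with $m\le A$. By lemma \ref{lem:away}, $LM(\frac12+1/\log Q,\Pi)\to1$ in probability. So $\Xi$ is defined with probability tending to one. Locally uniformly, it is then $1+o(1)$ times
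\[
 Y(z)=e^{(z-1)/2}L(\tfrac12+z/\log Q,\Pi)\,M(\tfrac12+1/\log Q,\Pi).
\]

Theorem \ref{thm:ratios} bounds $\E^h|Y(z)|^2$ polynomially in $|z|$ on each line $\Re z=r>0$, for $|z|\le\cL^3$. Apply Cauchy's formula to $\Xi(z)e^{z^2}$ in the strip $|\Re z|\le r$. Using evenness, and the convexity bound for $|z|>\cL^3$, we see that $\Xi$ is tight in the space of entire functions.

For a Haar distributed $g\in\mathrm{USp}(2N)$ with eigenangles $\pm\theta_k$, put
\[
 \Xi_N(z)=e^{(z-1)/2}\frac{\det(1-e^{-z/2N}g)}{\det(1-e^{-1/2N}g)}=\prod_{k=1}^N\frac{\cosh(z/2N)-\cos\theta_k}{\cosh(1/2N)-\cos\theta_k}.
\]
Its moments are given by \cite[Theorem 4.2]{CFZ}. That formula has the same shape as $R$, with $(1-e^{-x})^{-1}$ in place of $\zeta(1+x)$ and $e^{-2Nx}$ in place of $\gamma(x)$. In particular the $\Xi_N$ are tight, by the argument above.

We have $\gamma(z/\log Q)\to e^{-z}$ and $\zeta(1+x)\sim1/x$. So theorem \ref{thm:ratios} shows that, for $z_1,\dots,z_a\in(0,1]$,
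\[
 \lim_{n\to\infty}\E^h\,Y(z_1)\cdots Y(z_a)=\lim_{N\to\infty}\int\Xi_N(z_1)\cdots\Xi_N(z_a)\,dg .
\]
On $(0,1]$ we have $0\le\Xi_N\le1$. So these moments determine the limiting joint distributions. An entire function is determined by its values on $(0,1]$. Hence $\Xi$ and $\Xi_N$ converge in law to the same random entire function $\Xi_\infty$, and $\Xi_\infty(1)=1$. By Hurwitz's theorem their zero processes have the same limit. \qed

\section{Proofs of theorems \ref{thm:RH} and \ref{thm:SP}}

\begin{proof}[Proof of theorem \ref{thm:RH}]
The zeros of $\Xi_\infty$ form the limit of the determinantal process $\{\pm2iN\theta_k\}$ \cite{KS}. Almost surely they are simple, purely imaginary and nonzero.

The zeros of $\Xi$ are symmetric under $z\mapsto-\bar z$. So if a small disc centred on the imaginary axis contains exactly one zero of $\Xi$, that zero is on the axis. By \S\ref{sec:KS}, with harmonic probability tending to one, all zeros of $\Xi$ with $|z|\le T+2$ are therefore simple, purely imaginary and nonzero.

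By lemma \ref{lem:away} and the functional equation, with harmonic probability tending to one there is no zero with $|\Re z|\ge1$ and $|\Im z|\le T+|\Re z|$.

Let $\mathcal B$ be the set of forms for which one of these two statements fails. If $n\ge n_0(\ve,T)$ and $q\in\cP_n$ is large, then $\sum_{\Pi\in\mathcal B}\omega_\Pi\le\ve/(2C(\ve/2))$. Theorem \ref{thm:weights} now gives $|\mathcal B|\le\ve|H_n(q)|$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:SP}]
Let $\Pi$ have the property in theorem \ref{thm:RH}, with $T=1$. Then $L(\sigma,\Pi)$ is real and nonzero for $\sigma\ge1/2$, and it tends to $1$ at infinity. So it is positive there.

Every zero $z_\rho$ of $\Lambda(\frac12+z,\Pi)$ satisfies $|\Re z_\rho|<|\Im z_\rho|$, that is, $\Re z_\rho^{-2}<0$. Since this function is even and of order one,
\[
 \Lambda(\tfrac12+z,\Pi)=\Lambda(\tfrac12,\Pi)\prod_{\Im z_\rho>0}\big(1-z^2/z_\rho^2\big).
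\]
As in \cite{SZ}, we group each factor with its complex conjugate. This writes the product as an infinite product of polynomials in $z^2$ with positive coefficients. So all even Taylor coefficients of $\Lambda(s,\Pi)$ at $s=1/2$ are positive, and the odd ones vanish. Hence $L(s,\Pi)$ is super-positive.
\end{proof}

\end{document}
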